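\documentclass[a4paper,leqno,11pt]{amsart}
\usepackage[margin=1.2in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[colorlinks=true,citecolor=blue,linkcolor=blue]{hyperref}

\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbb F}
\newcommand{\PP}{\mathbb P}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\cS}{\mathcal S}
\newcommand{\cV}{\mathcal V}
\newcommand{\cX}{\mathcal X}
\newcommand{\fP}{\mathfrak P}
\newcommand{\Ku}{\mathcal{K}u}
\newcommand{\Db}{\mathrm{D}^{\mathrm b}}
\newcommand{\tH}{\widetilde H}
\newcommand{\tX}{\widetilde X}
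\newcommand{\us}{\underline{\sigma}}
\newcommand{\vv}{\mathbf v}
\newcommand{\ww}{\mathbf w}
\newcommand{\RcHom}{R\mathcal{H}om}
\newcommand{\prim}{\mathrm{prim}}
\newcommand{\Sh}{\mathrm{Sh}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Stab}{Stab}
\DeclareMathOperator{\CH}{CH}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\td}{td}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\len}{length}

\newtheorem{Thm}{Theorem}[section]
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Cor}[Thm]{Corollary}
\theoremstyle{definition}
\newtheorem{Def}[Thm]{Definition}
\newcommand{\step}[2]{\smallskip\noindent\emph{Step #1. #2}\ }
\numberwithin{equation}{section}

\begin{document}

\title[Kuznetsov components in every characteristic]{Moduli spaces for Kuznetsov components of cubic fourfolds in every characteristic}
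\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Bayer, Lahoz, Macr\`i, Nuer, Perry and Stellari extended Mukai's theory of moduli spaces on K3 surfaces to the Kuznetsov component of a complex cubic fourfold. We extend their theorem to algebraically closed fields of every characteristic. Stability conditions exist, and for a primitive class $\vv$ and a generic stability condition the moduli space is non-empty exactly when $\vv^2\geqslant-2$. It is then a smooth projective symplectic variety which lifts to a hyperk\"ahler variety of $\mathrm{K3}^{[n]}$ type.

We also prove the integral Tate conjecture for cubic fourfolds in characteristics two and three, and we determine when the Kuznetsov component is the derived category of a K3 surface.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

The Kuznetsov component of a smooth cubic fourfold $X\subset\PP^5$ is the category
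\[
\Ku(X)=\langle\cO_X,\cO_X(1),\cO_X(2)\rangle^\perp\subset\Db(X).
\]
Its Serre functor is the shift $[2]$, see \cite{Kuz19}. The main application of the theory of stability conditions in families is \cite[Theorem~1.6]{BLMNPS}. It says that, over $\C$, all Hodge classes of $\Ku(X)$ are algebraic, and that its moduli spaces of stable objects behave like those on a K3 surface. The proof uses the period map, Hodge loci and the base point free theorem. The authors note that many of their arguments can be adapted to positive characteristic, but that their strongest results are over $\C$.

In this paper we remove the hypothesis on the ground field. No prime is excluded, the cubic may be supersingular, and the characteristic may divide $\vv^2$.

\subsection*{Mukai's theory in positive characteristic}

Let $N(X)$ be the numerical Grothendieck group of $\Ku(X)$, with the Mukai pairing $(\vv,\ww)=-\chi(\vv,\ww)$. It embeds in the $\ell$-adic Mukai lattice $\tH_\ell(X)$, which has rank $24$. This lattice and the period domain $\fP_0\subset N(X)\otimes\C$ are recalled in Section~\ref{sec:setup}. Over the algebraic closure of a finitely generated field, a \emph{Tate class} is a class fixed by an open subgroup of the Galois group. A stability condition is \emph{$\vv$-generic} if all semistable objects of class $\vv$ are stable. For primitive $\vv$ this holds away from a locally finite set of walls.

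\begin{Thm}\label{thm:main}
Let $X$ be a smooth cubic fourfold over an algebraically closed field $k$ of characteristic $p>0$, and let $\ell\neq p$ be a prime. The space of numerical stability conditions on $\Ku(X)$ has a non-empty connected open subset $\Stab^\dagger(\Ku(X))$ which is a covering of a component of $\fP_0$. The submodule
\[
N(X)\otimes\Z_\ell\subset\tH_\ell(X)
\]
is saturated. If $k$ is the algebraic closure of a finitely generated field, it is the module of all Tate classes.

Moreover, let $\vv\in N(X)$ be primitive and let $\sigma\in\Stab^\dagger(\Ku(X))$ be $\vv$-generic. Then:
\begin{enumerate}[{\rm (1)}]
\item\label{main1} The moduli space $M_\sigma(\vv)$ is non-empty if and only if $\vv^2\geqslant-2$. In this case it is a smooth, connected, simply connected projective variety of dimension $2n=\vv^2+2$, with a closed non-degenerate $2$-form. It is the special fiber of a smooth projective scheme over a finite extension of $W(k)$ whose geometric generic fiber is deformation equivalent to the Hilbert scheme of $n$ points on a K3 surface.
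\item\label{main2} If $\vv^2\geqslant0$, the twisted universal family induces an isometry
\[
\theta\colon H^2(M_\sigma(\vv),\Z_\ell(1))\xrightarrow{\ \sim\ }
\begin{cases}\vv^\perp&\text{if }\vv^2>0,\\ \vv^\perp/\Z_\ell\vv&\text{if }\vv^2=0,\end{cases}
\]
where the source carries the Beauville--Bogomolov form and $\vv^\perp\subset\tH_\ell(X)$.
\end{enumerate}
\end{Thm}

\subsection*{Applications}

The first consequence is the integral Tate conjecture. It was proved for $p\geqslant5$ by Charles and Pirutka \cite{CP}. For $p=2$, even the statement with rational coefficients is new as far as we know.

\begin{Cor}\label{cor:tate}
Let $X$ be a smooth cubic fourfold over the algebraic closure of a finitely generated field of characteristic $p>0$, and let $\ell\neq p$. Every Tate class in $H^4(X,\Z_\ell(2))$ lies in the image of $\CH^2(X)\otimes\Z_\ell$.
\end{Cor}

The second extends \cite[Corollary~1.7]{BLMNPS}, and with it the theorem of Addington and Thomas \cite{AT}.

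\begin{Cor}\label{cor:k3}
Let $X$ be as in Theorem~\ref{thm:main}. There is an equivalence $\Ku(X)\simeq\Db(S,\alpha)$ with a twisted K3 surface if and only if $N(X)$ contains a non-zero isotropic vector. One can take $\alpha=0$ if and only if $N(X)$ contains a hyperbolic plane. In particular, the Kuznetsov component of every supersingular cubic fourfold over $\overline\F_p$ is the derived category of a twisted K3 surface.
\end{Cor}

\subsection*{Strategy of the proof: lifting, a Bogomolov inequality, and Seshadri constants}

We lift the pair $(X,\vv)$ to characteristic zero, extend $\sigma$ to a stability condition over the lift, and specialize the complex theorem. This requires three ingredients.

First, any ten classes of $N(X)$ lift simultaneously (Theorem~\ref{thm:lift}). The classes themselves must lift, and not only their multiples by a power of $p$. We achieve this through line bundles on the variety of lines.

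Second, the construction of stability conditions in \cite{BLMS} assumes $p\neq2$. We prove its two geometric inputs in all characteristics. For the Bogomolov inequality, we observe that a minimal counterexample has \emph{stable} restriction to a plane. This reduces the proof to one application of Riemann--Roch (Theorem~\ref{thm:bog}).

Third, ampleness does not specialize, and the base point free theorem is not available. We apply the Positivity Lemma of \cite{BM} to auxiliary families of kernels and extensions. This bounds the Seshadri constants of the determinant line bundle from below (Theorem~\ref{thm:ample}).

The statement on Tate classes also needs the Tate conjecture with rational coefficients. For odd $p$ it is due to Madapusi Pera \cite{MP}, and we prove it for $p=2$ (Theorem~\ref{thm:tate2}).

\subsection*{Relation with existing works and open questions}

Over $\C$, Sacc\`a \cite{Sac} extended \cite[Theorem~1.6]{BLMNPS} to non-primitive classes. General projectivity criteria in characteristic zero are given in \cite{VP,NTT}, and complex moduli spaces on hypersurface categories are studied in \cite{ALT}. Stability conditions on the whole derived category of a projective family over an arbitrary base are constructed in \cite{LLL}.

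For sheaves on K3 surfaces in positive characteristic, the approach by lifting appears in \cite{Cha,FL}. Our lifting theorem adapts the arguments of Deligne \cite{Del81} and Ogus \cite{Ogu}, see also \cite{LO}. The elementary modifications in Theorem~\ref{thm:bog} are those of Langer's restriction theorem \cite{Lan}. The proof of Theorem~\ref{thm:tate2} follows Madapusi Pera's method, including a finiteness argument which goes back to Tate and Kisin \cite{Kis}. For K3 surfaces in characteristic two, that method was carried out in \cite{KM,IIK} by proving that the period map is \'etale. We use a monodromy argument instead, in the spirit of \cite{HYZ}.

We leave two questions open. We do not prove that the Hodge numbers of $M_\sigma(\vv)$ equal those of its lift. In particular, we do not claim that its $2$-form is unique up to scalars. Also, our deformation to a Hilbert scheme passes through characteristic zero, and we do not construct one over $k$.

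\subsection*{Structure of the paper}

Section~\ref{sec:setup} fixes notation and states the results of \cite{BLMNPS} that we use. The three ingredients above are proved in Sections~\ref{sec:lift}, \ref{sec:stab} and \ref{sec:proj}. Section~\ref{sec:tate} treats the Tate conjecture in characteristic two; it is used only for the statements on Tate classes and on supersingular cubics. The main results are proved in Section~\ref{sec:proofs}.

\section{Setup, notation, and some terminology}\label{sec:setup}

\subsection*{Main Setup}
Throughout, $X$ is a smooth cubic fourfold over an algebraically closed field $k$ of characteristic $p>0$, with hyperplane class $H$, and $W=W(k)$. A \emph{lift} of $X$ is a smooth cubic $\cX\subset\PP^5_R$ with special fiber $X$, where $R$ is the ring of integers of a finite extension $K$ of $W[1/p]$. We freely replace $K$ by finite extensions.

The group $N(X)$ does not change under extensions of algebraically closed fields. Stability conditions and their moduli spaces are compatible with such extensions \cite[Theorem~12.17]{BLMNPS}. We may therefore assume that $k$ is countable. We choose an isomorphism $\overline K\cong\C$ and write $X_\C$ for the geometric generic fiber of a lift. We identify the $\ell$-adic cohomology groups of $X$ and $X_\C$.

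Recall that $\Pic X=\Z H$. The Hodge numbers of $X$ are those of $X_\C$, the Hodge--de Rham spectral sequence degenerates, and the crystalline cohomology is torsion free \cite{Del73}. In particular $h^{3,1}=1$ and $h^{2,2}=21$. We write $B\subset\PP^{55}_\Z$ for the scheme of smooth cubic fourfolds.

\subsection*{The Mukai lattice}
On $\bigoplus_iH^{2i}(X,\Q_\ell(i))$ put $(x,y)=-\int x^\vee y\td_X$. We define $\tH_\ell(X)$ as the set of classes $x=(x_0,\dots,x_4)$ such that $(e^{jH},x)=0$ for $j=0,1,2$, and such that the rank $x_0$ and the Chern classes $x_1$ and $x_1^2/2-x_2$ are integral.

Over $\C$, the same conditions in singular cohomology describe the Chern characters of elements of the Mukai lattice $\tH(\Ku(X_\C),\Z)$ of \cite{AT}. Indeed, a class with integral rank, $c_1$ and $c_2$ differs from the class of an element of $K_{\mathrm{top}}(X_\C)$ by a rational combination of the structure sheaves of a line and a point. The orthogonality conditions force both coefficients to be integers. Hence
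\[
\tH_\ell(X)=\tH(\Ku(X_\C),\Z)\otimes\Z_\ell .
\]
The projections to $\Ku(X)$ of line bundles on a line span a root lattice $A_2\subset N(X)$. Its orthogonal complement in the Mukai lattice is $H^4_\prim$, with the intersection form multiplied by $-1$, see \cite[Proposition~2.3]{AT}.

The variety of lines $F$ of $X$ is smooth and projective of dimension four \cite{AK}. Let $g$ be its Pl\"ucker class, and let $P\subset F\times X$ be the universal line. By \cite{BD}, the correspondence $P$ induces an isomorphism of Hodge structures $a\colon H^4(X_\C,\Z(2))\to H^2(F_\C,\Z(1))$ with
\begin{equation}\label{eq:BD}
a(H^2)=g,\qquad g^3a(x)=0,\qquad g^2a(x)a(y)=-6\,x\cdot y\qquad\text{for primitive }x,y.
\end{equation}
The same then holds in the $\ell$-adic cohomology of $X$.

\begin{Lem}\label{lem:index}
The lattice $N(X)$ is the image of $\ch\colon K_0(\Ku(X))\to\tH_\ell(X)$. The complement $A_2^\perp\subset N(X)$ is negative definite.
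\end{Lem}

\begin{proof}
Let $x$ be a rational cycle of codimension two with non-zero primitive cohomology class. The divisor $a(x)$ has non-zero cohomology class, so it is not numerically trivial. The Hodge index theorem and \eqref{eq:BD} give $x^2>0$. Both claims follow.
\end{proof}

In particular, specialization is an isometric embedding $N(X_\C)\subset N(X)$ for every lift. We write central charges as $Z=(\Omega,-)$ with $\Omega\in N(X)\otimes\C$. The domain $\fP_0$ consists of those $\Omega$ whose real and imaginary parts span a positive definite plane which is not orthogonal to any class of square $-2$ in $N(X)$.

\subsection*{Stability conditions in families}
We use the following two results.

\begin{Thm}[{\cite[Theorems~29.1 and 29.2]{BLMNPS}}]\label{thm:complex}
The lattice $N(X_\C)$ consists of all Hodge classes in $\tH(\Ku(X_\C),\Z)$. Let $\tau$ lie in the connected component $\Stab^\dagger(\Ku(X_\C))$ containing the stability conditions of \cite{BLMS}. Let $\vv\in N(X_\C)$ be primitive with $\vv^2=2n-2\geqslant-2$. Then there is a $\tau$-semistable object of class $\vv$. If $\tau$ is $\vv$-generic, $M_\tau(\vv)$ is a projective manifold of $\mathrm{K3}^{[n]}$ type. The universal family identifies $H^2(M_\tau(\vv),\Z)$ isometrically with $\vv^\perp$ if $n>1$, and with $\vv^\perp/\Z\vv$ if $n=1$.
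\end{Thm}

Here the existence of semistable objects for non-generic $\tau$ follows from the generic case, because semistability is a closed condition on $\tau$.

\begin{Thm}[{\cite[Theorem~22.2, Lemma~21.22, Theorems~21.24 and 21.25]{BLMNPS}}]\label{thm:families}
Let $\us$ be a stability condition on $\Ku(\cX)$ over $R$ with respect to a lattice $\Lambda$, in the sense of \cite[Definition~21.15]{BLMNPS}, with central charge $Z$.
\begin{enumerate}[{\rm (1)}]
\item\label{fam:def} Suppose that $\us$ has the support property for a quadratic form $Q$. Every path starting at $Z$, of central charges whose kernels are negative definite for $Q$, lifts uniquely to a path of stability conditions over $R$ starting at $\us$.
\item\label{fam:proper} The stack of semistable objects of class $\vv$ is of finite type over $R$. Each of its points over a finite extension of $K$ extends over the ring of integers. If all its objects are geometrically stable, it is a $\mathbb G_m$-gerbe over a proper algebraic space.
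\item\label{fam:pos} Suppose that all semistable objects of class $\vv$ on the special fiber are stable. For every family $\cE$ of such objects over a smooth projective curve,
\[
\Im\Bigl(Z(R\mathrm{pr}_{X*}\cE)\cdot\overline{Z(\vv)}\Bigr)\leqslant0.
\]
\end{enumerate}
\end{Thm}

\section{Lifting algebraic classes}\label{sec:lift}

The goal of this section is the following result.

\begin{Thm}\label{thm:lift}
Given at most ten classes in $N(X)$, there is a lift of $X$ for which all of them lie in $N(X_\C)$.
\end{Thm}

We first show that lifting a line bundle on $F$ imposes one equation. We then show that these equations cannot force $p=0$.

\begin{Lem}\label{lem:OF}
We have $h^0(\cO_F)=h^2(\cO_F)=1$ and $h^1(\cO_F)=0$.
\end{Lem}

\begin{proof}
Since $P\to F$ is a $\PP^1$-bundle, we may compute on $P$. The $\PP^3$-bundle $q\colon\PP(T_X)\to X$ parametrizes a point of $X$ with a tangent line at that point. The cubic forms on the line which vanish to second order at the point form a bundle of rank two. It is an extension of $\cO_q(2)\otimes\cO_X(3)$ by $\cO_q(3)\otimes\cO_X(3)$. The equation of $X$ is a section of this bundle, and its zero scheme is $P$, of codimension two.

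The middle term of the Koszul complex is killed by $Rq_*$. For the last term we have
\[
R^3q_*\cO_q(-5)\otimes\cO_X(-6)=T_X(-3)=\Omega^3_X .
\]
We get an exact triangle $\cO_X\to Rq_*\cO_P\to\Omega_X^3[-1]$, and the lemma follows from the Hodge numbers of $X$.
\end{proof}

\begin{Lem}\label{lem:KS}
The Kodaira--Spencer map $T_{[X]}B_k\to\Hom(H^1(\Omega^3_X),H^2(\Omega^2_X))$ has kernel of dimension at most $35$.
\end{Lem}

\begin{proof}
The kernel of $T_{[X]}B_k=H^0(\cO_X(3))\to H^1(T_X)$ is a quotient of $H^0(T_{\PP^5}|_X)$, which has dimension $35$. The group $H^1(\Omega^3_X)=H^1(T_X(-3))$ is spanned by the class of the normal bundle sequence. Multiplication by this class, $H^1(T_X)\to H^2(\Omega_X^2)$, is the boundary map of the twisted exterior square of that sequence,
\[
0\to\Omega_X^2\to\Omega^3_{\PP^5}(3)|_X\to T_X\to0.
\]
It is injective because $H^1(\Omega^3_{\PP^5}(3))=H^2(\Omega^3_{\PP^5})=0$.
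\end{proof}

\begin{Lem}\label{lem:dim}
Let $Y$ be a smooth connected affine $k$-scheme with an unramified morphism to $B_k$. Suppose that the family of cubics over $Y$ carries $r+1$ cycle classes of codimension two with non-degenerate intersection matrix on the fibers. Then
\[
\dim Y\leqslant35+\max(r,20-r).
\]
\end{Lem}

\begin{proof}
Let $(\cH,\Phi)$ be the locally free $F$-crystal of fourth crystalline cohomology on $Y$. The cycles give horizontal sections with $\Phi t=p^2t$. Let $T$ be the saturation of their $\Z_p$-span among all horizontal sections. It is free of rank $r+1$, since it embeds in a fiber of $\cH$. Let $t_0,\dots,t_r$ be a basis.

Let $\kappa$ be an algebraic closure of $k(Y)$, and let $H_\kappa$ be the value of $\cH$ on $W(\kappa)$. A horizontal section which vanishes in $H_\kappa/p$ vanishes modulo $p$ everywhere. It is therefore $p$ times a horizontal section. Thus $T/p\to H_\kappa/p$ is injective.

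By Mazur's theorem \cite[Theorem~8.26]{BO}, the Hodge filtration $\mathrm{Fil}^i\subset H_\kappa/p$ is the reduction of $\Phi^{-1}(p^iH_\kappa)$. Hence the image $E$ of $T\otimes\kappa\to H_\kappa/p$ lies in $\mathrm{Fil}^2$. It is defined over $k(Y)$ and stable under the Gauss--Manin connection $\nabla$. Let $\omega$ generate the line $\mathrm{Fil}^3$ over $k(Y)$. Let $I\subset\mathrm{Fil}^2/\mathrm{Fil}^3$ be the span of the derivatives of $\omega$ along $Y$. By Lemma~\ref{lem:KS}, applied over $\kappa$, we have $\dim Y\leqslant35+\dim I$.

If $\omega\in E$, then $I\subset E/\mathrm{Fil}^3$, so $\dim I\leqslant r$.

Suppose that $\omega\notin E$. We claim that $T\otimes\kappa\to E$ is injective. Let $\sum c_it_i=py$ with $c_i\in W(\kappa)$ and $y\in H_\kappa$. If $\varphi$ is the Frobenius of $W(\kappa)$, then $x=\sum\varphi^{-1}(c_i)t_i$ satisfies $\Phi x=p^3y$. Its reduction lies in $E\cap\mathrm{Fil}^3=0$. So the kernel of $T\otimes\kappa\to E$ is stable under $\varphi^{-1}$. It is therefore spanned by elements of $T/p$, and it vanishes.

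It follows that $E$ has image of dimension $r+1$ in the $21$-dimensional space $\mathrm{Fil}^2/\mathrm{Fil}^3$. Differentiating $\omega\cdot t_i=0$ shows that $I$ is orthogonal to this image. Hence $\dim I\leqslant20-r$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lift}]
Since $A_2$ has discriminant three, it is saturated in $N(X)$. It is therefore enough to lift classes $\vv_1,\dots,\vv_r$, with $r\leqslant10$, which are linearly independent modulo $A_2$. Represent $\vv_i$ by an object $E_i$, and let $\cL_i$ be the line bundle $a(c_2(E_i))$ on $F$.

Consider the relative Picard scheme of the family of varieties of lines over $B_W$, and let $\Pi$ be its $r$-fold fiber power. By Lemma~\ref{lem:OF} and obstruction theory, as in \cite[Section~1]{Del81}, $\Pi$ is unramified over $B_W$. Its complete local ring at $(\cL_1,\dots,\cL_r)$ is the quotient of $W[[t_1,\dots,t_{55}]]$ by $r$ equations. Let $Y$ be a reduced irreducible component through this point. Then $\dim Y\geqslant56-r$.

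Suppose that $p=0$ on $Y$. \'Etale locally on $Y$ we have line bundles deforming the $\cL_i$. Apply the correspondence $P$ to the one-cycles $c_1(\cL_i)g^2$. This gives $r$ cycles of codimension two on the family of cubics. By \eqref{eq:BD} and Lemma~\ref{lem:index}, these cycles and $H^2$ have non-degenerate intersection matrix on $X$, hence on all fibers. Lemma~\ref{lem:dim}, applied to a smooth affine scheme \'etale over $Y$, gives $\dim Y\leqslant55-r$. This is a contradiction.

So $Y$ is flat over $W$, and there is a lift of $X$ to whose variety of lines all the $\cL_i$ extend. Since $a$ is an integral Hodge isomorphism, each $c_2(E_i)$ corresponds to an integral Hodge class on $X_\C$. The components of $\ch(E_i)$ outside $H^4$ are rational multiples of powers of $H$. By the description of the Mukai lattice in Section~\ref{sec:setup}, $\vv_i$ is a Hodge class in $\tH(\Ku(X_\C),\Z)$. It lies in $N(X_\C)$ by Theorem~\ref{thm:complex}.
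\end{proof}

\section{Stability conditions over a lift}\label{sec:stab}

In this section we carry out the construction of \cite{BLMS} and \cite[Section~30]{BLMNPS} over $R$, without inverting $2$.

\subsection{The Clifford algebra}

The cubic $X$ contains only finitely many planes. Indeed, the normal bundle of a plane is the kernel of a surjection $\cO(1)^3\to\cO(3)$. It has no sections, since a regular sequence of three quadrics has no linear syzygy. We fix a line $L\subset X$ which lies in no plane of $X$. As the scheme of lines is smooth, $L$ extends to every lift. In this subsection we work over $R$ or over a geometric fiber, and we write $X$ for the cubic in both cases.

Let $\varepsilon\colon\tX\to X$ be the blow-up of $L$, with exceptional divisor $D$. The class $h=H-D$ defines a conic bundle $\pi\colon\tX\to\PP^3$, and $K_{\tX}=-H-2h$. We have $\Pic\tX=\Z H\oplus\Z h$. The conic bundle is cut out in $\PP(\cV)$, where $\cV=\cO^2\oplus\cO(-1)$, by a quadratic form $q\colon\cV\to\cO(1)$. By the choice of $L$, the form $q$ is non-zero on each fiber.

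Let $\bigoplus_{j\in\Z}\cB_j$ be the Clifford algebra. It is generated by $\cV$ in degree one and the central line bundles $\cO(\pm1)$ in degrees $\pm2$, with relations $u^2=q(u)$. Thus $\cB_{j+2}=\cB_j(1)$, and
\begin{equation}\label{eq:B}
\cB_0\cong\cO\oplus\cO(-1)\oplus\cO(-2)^2,\qquad \cB_1\cong\cO^2\oplus\cO(-1)\oplus\cO(-2).
\end{equation}
Locally there is a vector $u_0$ with $q(u_0)$ invertible. Hence the $\cB_j$ are invertible $\cB_0$-bimodules, with $\cB_i\otimes_{\cB_0}\cB_j=\cB_{i+j}$. Modules are right modules.

The projection $t\colon\cB_1\to\cB_1/\cV=\cO(-2)$ gives a perfect pairing of $\cB_0$ with $\cB_1$, as one sees on the associated exterior algebra. It satisfies $t(xy)=t(yx)$ for $x\in\cB_0$, because the commutator with a product of two vectors is a derivation which acts on $\cV$ with trace zero. Therefore
\begin{equation}\label{eq:dual}
\cB_0^\vee\otimes\omega_{\PP^3}\cong\cB_{-3}\quad\text{as bimodules}.
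\end{equation}

Left multiplication by the tautological vector gives an exact sequence on $\PP(\cV)$,
\begin{equation}\label{eq:S}
0\to\cB_{-1}(-H)\to\cB_0\to\cS\to0 .
\end{equation}
The sheaf $\cS$ is maximal Cohen--Macaulay on the regular scheme $\tX$, hence locally free. Taking first Chern classes shows that it has rank two. Put
\[
\Psi(E)=R\pi_*\bigl(E\otimes\cS(h-H)\bigr)\in\Db(\PP^3,\cB_0).
\]
From \eqref{eq:S} we find
\begin{equation}\label{eq:Psi}
\Psi(\cO(mh))=0,\qquad\Psi(\cO(H))=\cB_2,\qquad\Psi(\cO(mh-H))=\cB_{2m-1}[-1].
\end{equation}
Up to a shift, this is the functor of \cite[Section~7]{BLMS}. The first part of the next result is Kuznetsov's theorem on quadric fibrations \cite{Kuz08}, see also \cite{ABB}. We include a proof valid over $R$.

\begin{Prop}\label{prop:sod}
The functor $\Psi$ is an equivalence from $\cK=\ker R\pi_*\subset\Db(\tX)$ to $\Db(\PP^3,\cB_0)$, and every object of the latter category is perfect. The functor $\Psi\varepsilon^*$ is fully faithful on $\Ku(X)$, and
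\[
\Db(\PP^3,\cB_0)=\langle\Psi\varepsilon^*\Ku(X),\cB_1,\cB_2,\cB_3\rangle .
\]
\end{Prop}

\begin{proof}
\step{1}{The algebra $\cB_0$ is the relative derived endomorphism algebra of $\cS$.}
On a fiber of $\pi$, an endomorphism of $\cS$ lifts uniquely to an endomorphism of the resolution \eqref{eq:S}. Its component on $\cB_0$ commutes with left multiplication by the elements $uu_0^{-1}$, and these generate $\cB_0$. So it is a right multiplication. Thus $h^0(\mathcal{E}nd\,\cS)=4=\chi(\mathcal{E}nd\,\cS)$ on every fiber, and $h^1=0$.

\step{2}{The equivalence.}
The section $1$ of $\cS$ vanishes nowhere, since the tautological vector is nilpotent on $\tX$. As $\cS$ has degree two on the fibers, it is an extension of some $\cO(H+mh)$ by $\cO$. Locally on $\PP^3$, two sections generate $\cO(H)$. By the Koszul complex, $\cO$ and $\cO(H)$ then generate the derived category. Hence so do $\cO$ and $\cS^\vee(H)$.

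By Step~1, the left adjoint of $\Psi$ is fully faithful on unbounded quasi-coherent derived categories. By the previous paragraph and \eqref{eq:Psi}, the kernel of $\Psi$ is the image of $\pi^*$. So $\Psi$ is an equivalence on the unbounded kernel of $R\pi_*$. It and its inverse preserve bounded above coherent complexes. The fibers of $\pi$ are curves, so the hypercohomology spectral sequences of $R\pi_*$ and $\Psi$ degenerate. Thus $\ker R\pi_*$ is closed under taking cohomology sheaves, and an object of it is bounded exactly when its image under $\Psi$ is. This gives the equivalence of bounded categories. Objects of $\cK$ are compact because $\tX$ is regular, so their images are perfect.

\step{3}{The decomposition.}
Consider the seven line bundles
\[
\cO,\quad\cO(h),\quad\cO(2h),\quad\cO(h-H),\quad\cO(H),\quad\cO(2h-H),\quad\cO(H+h).
\]
They have the form $\cO(iH-jD)$ with $0\leqslant i,j\leqslant2$, so they are left orthogonal to $\varepsilon^*\Ku(X)$. Cones of multiplication by the equation of $D$ give $\cO_D$, $\cO_D(H)$, $\cO_D(H-D)$ and $\cO_D(2H-D)$. The first two of these generate $\cO_D(2H)$, and we then obtain $\cO(2H)$. By the blow-up formula, the seven line bundles generate ${}^\perp\varepsilon^*\Ku(X)$.

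Let $\cG$ be the right orthogonal of the first six. Using $R\pi_*\cO(H)=\cV^\vee$ and $R\pi_*\cO(-H)=\cO(-2)[-1]$, we see that $\cO(-h)\in\cG$. Since $\cO(H+h+K_{\tX})=\cO(-h)$, Serre duality gives
\[
\varepsilon^*\Ku(X)=\cG\cap{}^\perp\cO(-h).
\]
Mutation through $\cO(-h)$ does not change images under $\Psi$. It identifies this category with
\[
\cG\cap\cO(-h)^\perp=\cK\cap\langle\cO(h-H),\cO(H),\cO(2h-H)\rangle^\perp .
\]
By \eqref{eq:Psi} and Step~2, $\Psi$ maps the latter isomorphically onto $\langle\cB_1,\cB_2,\cB_3\rangle^\perp$. Finally, $\cB_1,\cB_2,\cB_3$ is an exceptional collection by \eqref{eq:B}.
\end{proof}

\subsection{The Bogomolov inequality}

In this subsection we work over a geometric fiber. Ranks, slopes and Chern characters of $\cB_0$-modules are those of the underlying sheaves. Following \cite{BLMS}, put
\[
\ch_\cB=\bigl(\rk,\ \ch_1,\ \ch_2-\tfrac{11}{32}\rk\bigr),\qquad
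\Delta=\ch_1^2-2\rk\cdot\bigl(\ch_2-\tfrac{11}{32}\rk\bigr).
\]
By \eqref{eq:B}, we have $\ch_\cB(\cB_j)=4e^{(2j-5)h/4}$ modulo $h^3$. In particular $\Delta(\cB_j)=0$.

\begin{Lem}\label{lem:RR}
For $E\in\Db(\PP^3,\cB_0)$, the rank of $E$ is divisible by four. Moreover,
\[
\ch_\cB(E\otimes_{\cB_0}\cB_1)\equiv e^{h/2}\ch_\cB(E)\bmod h^3,\qquad
\chi(E,E)-\chi(E,E(-1))=\frac{(\rk E)^2}{16}-\frac{\Delta(E)}4 .
\]
\end{Lem}

\begin{proof}
The rank of $\Psi(G)$ is twice the degree of $G$ on a conic. This degree is even because $\Pic\tX=\Z H\oplus\Z h$.

Let $V$ be the rational numerical Grothendieck group of $\Db(\PP^3,\cB_0)$, and let $\eta[E]=[E]-[E(-h)]$. On $\tX$, divisors and curves span spaces of dimension two modulo numerical equivalence. So $\eta$ has rank at most $1+2+2+1=6$ on the numerical Grothendieck group of $\tX$. It has rank three on the summand pulled back from $\PP^3$, hence rank at most three on $V$.

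The map $\ch_\cB$ vanishes on $\ker\eta$, and its values on the $\cB_j$ span $\Q^3$. Thus $V/\ker\eta$ is spanned by the $\cB_j$. Tensoring with $\cB_1$ and the form $\chi(x,\eta y)$ both descend to this quotient. It remains to check the two formulas on the $\cB_j$, the second in polarized form. The first is clear. For $m=j-i$, \eqref{eq:B} gives
\[
\chi(\cB_i,\eta\cB_j)=\chi(\PP^2,\cB_m|_{\PP^2})=1+\tfrac m2+\tfrac{m^2}2 .
\]
Its symmetrization is $1+m^2/2$, while $\Delta(\cB_i,\cB_j)=-2m^2$. This proves the second formula.
\end{proof}

For $p\neq2$ the next result is \cite[Theorem~8.3]{BLMS}.

\begin{Thm}\label{thm:bog}
Every torsion free slope-semistable $\cB_0$-module $E$ satisfies $\Delta(E)\geqslant0$.
\end{Thm}

\begin{proof}
For fixed rank, $\Delta$ takes discrete values and is bounded below on semistable modules. Indeed, let $E_1\subset E$ be the maximal destabilizing subsheaf of the underlying sheaf. The image of $E_1\otimes\cB_0$ is a submodule of slope at least $\mu(E_1)-2$, so $\mu(E_1)\leqslant\mu(E)+2$. The lower bound now follows from the Bogomolov inequality for sheaves in arbitrary characteristic \cite[Section~3]{Lan}.

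Suppose that the theorem fails. Choose a counterexample $E$ of minimal rank $r$, and among these one with minimal $\Delta$. Let $\mu=\mu(E)$, and let $G$ be the restriction of $E$ to a general plane. It is torsion free on the plane. We claim that it is slope-stable.

Otherwise $G$ has a torsion free quotient module $Q$ of rank $0<s<r$ with $\mu(Q)\leqslant\mu$. Let $E'$ be the kernel of $E\to Q$. Then
\begin{equation}\label{eq:mod}
\Delta(E')=\Delta(E)-s(r-s)-2rs\bigl(\mu-\mu(Q)\bigr)<-s(r-s).
\end{equation}
In particular $\Delta(E')<\Delta(E)$, so $E'$ is unstable. Its Harder--Narasimhan factors have ranks $r_i<r$, and hence satisfy $\Delta\geqslant0$. Their slopes $\mu_i$ lie in $[\mu-1,\mu]$, because $E(-1)\subset E'\subset E$. Their weighted mean is $\mu'=\mu-s/r$. Therefore
\[
\Delta(E')\geqslant-r\sum_ir_i(\mu_i-\mu')^2\geqslant-r^2(\mu-\mu')(\mu'-\mu+1)=-s(r-s).
\]
This contradicts \eqref{eq:mod} and proves the claim.

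By \eqref{eq:dual} and adjunction, $\Ext^j(E,G)$ is dual to $\Ext^{2-j}(G,G\otimes_{\cB_0}\cB_{-1})$, computed on the plane. Apply Lemma~\ref{lem:RR} to modules supported on the plane. It shows that $G\otimes_{\cB_0}\cB_{-1}$ is stable of slope $\mu-1/2$. So $\Ext^j(E,G)=0$ for $j\geqslant2$, while $\Hom(E,G)$ has dimension one. Hence
\[
\frac{r^2}{16}-\frac{\Delta(E)}4=\chi(E,G)\leqslant1.
\]
Since $r\geqslant4$, we get $\Delta(E)\geqslant0$, a contradiction.
\end{proof}

\subsection{Existence of stability conditions}

\begin{Prop}\label{prop:sigmaL}
For every lift $\cX$ there is a stability condition $\us_L$ on $\Ku(\cX)$ over $R$ with respect to $N(X)$. Its special fiber $\sigma_L$ does not depend on the lift, and its geometric generic fiber is one of the stability conditions of \cite{BLMS}. Its central charge $\Omega_L$ lies in $\fP_0$.
\end{Prop}

\begin{proof}
We follow the first part of the proof of \cite[Proposition~30.5]{BLMNPS}. It starts from slope stability for $\cB_0$-modules, passes to tilt stability for $\ch_\cB$, rotates, and restricts to $\Ku(\cX)$. The general results used there are \cite[Examples~21.8 and 21.18, Propositions~25.1, 25.3 and 26.1, Theorem~23.1]{BLMNPS}. They hold over a Nagata base of any characteristic, and their boundedness assertions rest on \cite{Lan}. They require the decomposition of Proposition~\ref{prop:sod}, the inequality of Theorem~\ref{thm:bog} on the geometric fibers, and the following conditions on the rotated heart $\cA$ of each fiber:
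\begin{enumerate}[{\rm (a)}]
\item for $j=1,2,3$, the object $\cB_j$ lies in $\cA$, has non-zero central charge, and is sent into $\cA[1]$ by the Serre functor;
\item a class coming from $\Ku$ with $\ch_\cB=0$ has $\ch_3=0$.
\end{enumerate}

Take the tilt parameters $\beta=-1$ and $\alpha=1/8$, and rotate at tilt slope zero. Each $\cB_j$ is locally free with $\Delta=0$, and it is slope-stable because it has rank four. Hence $\cB_j$ is tilt-stable for $j\geqslant1$, and so is $\cB_j[1]$ for $j\leqslant0$. This is a formal consequence of the Bogomolov inequality, see \cite[Sections~2 and 9]{BLMS}. The tilt slope is $(x^2-\alpha^2)/2x$ with $x=(2j-1)/4$. It is positive for $j\geqslant1$ and negative for $j\leqslant0$. Thus $\cB_j$ and $\cB_{j-3}[2]$ lie in $\cA$ for $j=1,2,3$. By \eqref{eq:dual}, the Serre functor sends $\cB_j$ to $\cB_{j-3}[3]$. This proves (a). Condition (b) holds because $\chi(\cB_2,-)$ vanishes on $\Ku$.

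We obtain a stability condition over $R$ with respect to the Chern character on $\PP^3$. It is constructed fiber by fiber, so its special fiber is independent of the lift. Since $\cS$ is an extension of line bundles, the central charge of $E$ depends only on the numbers $H^{4-i}\ch_i(E)$. So $\Omega_L\in A_2\otimes\C$. On the generic fiber, \cite[Proposition~9.10]{BLMS} shows that its real and imaginary parts span $A_2\otimes\R$.

We now pass to the lattice $N(X)$, using specialization on the generic fiber. Classes in $N(X)$ are locally constant in families, by Lemma~\ref{lem:index}. Boundedness is preserved when the lattice is refined. The class $\ww$ of a geometrically stable object on either fiber satisfies $\ww^2\geqslant-2$ and $Z(\ww)\neq0$. Since $Z$ has discrete image and negative definite kernel, there is a constant $c$ with $\|\ww\|\leqslant c|Z(\ww)|$ for all such $\ww$. This is the support property.

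Finally, suppose that $\ww\in A_2^\perp\subset N(X)$ has square $-2$. By Theorem~\ref{thm:lift}, it lies in $N(X_\C)$ for some lift. Theorem~\ref{thm:complex} then gives a semistable object with central charge zero, which is absurd. So $\Omega_L\in\fP_0$.
\end{proof}

\begin{Def}
We let $\Stab^\dagger(\Ku(X))$ be the connected component containing $\sigma_L$ of the set of stability conditions with respect to $N(X)$ whose central charge lies in $\fP_0$.
\end{Def}

Our results hold for each choice of the line $L$.

\begin{Prop}\label{prop:extend}
The space $\Stab^\dagger(\Ku(X))$ is a covering of a component of $\fP_0$. For every lift $\cX$, each $\sigma\in\Stab^\dagger(\Ku(X))$ is the special fiber of a stability condition $\us$ over $R$ whose geometric generic fiber lies in $\Stab^\dagger(\Ku(X_\C))$.
\end{Prop}

\begin{proof}
For $\Omega$ in a compact subset of $\fP_0$, there is a constant $c$ such that $\|\ww\|\leqslant c|(\Omega,\ww)|$ for all $\ww\in N(X)$ with $\ww^2\geqslant-2$, see \cite[Section~8]{Bri08}. So every stability condition with such a central charge, over $k$ or over $R$, has the support property for the form $c^2|Z|^2-\|\cdot\|^2$. This gives the covering property, as in \emph{loc.\ cit.}

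Join $\sigma_L$ to $\sigma$ by a path. By Theorem~\ref{thm:families}.\eqref{fam:def} and the uniform support property, the path of central charges lifts to a path of stability conditions over $R$ starting at $\us_L$. By uniqueness of lifts, its special fiber is the given path. Its geometric generic fiber is a path of stability conditions with respect to $N(X_\C)$. This path stays in the connected component $\Stab^\dagger(\Ku(X_\C))$.
\end{proof}

\begin{Cor}\label{cor:nonempty}
Let $\vv\in N(X)$ be primitive with $\vv^2\geqslant-2$, and let $\sigma\in\Stab^\dagger(\Ku(X))$. Then there is a $\sigma$-semistable object of class $\vv$.
\end{Cor}

\begin{proof}
Choose a lift with $\vv\in N(X_\C)$, and extend $\sigma$ over it. By Theorem~\ref{thm:complex}, there is a semistable object of class $\vv$ over a finite extension of $K$. It specializes by Theorem~\ref{thm:families}.\eqref{fam:proper}.
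\end{proof}

\section{Projectivity}\label{sec:proj}

Let $\vv$ be primitive with $\vv^2\geqslant0$, and let $\sigma=(Z,\cP)\in\Stab^\dagger(\Ku(X))$ be $\vv$-generic. By Proposition~\ref{prop:extend} and Theorem~\ref{thm:families}.\eqref{fam:proper}, $M=M_\sigma(\vv)$ is a proper algebraic space. It does not change under small deformations of $\sigma$, or under the action of $\widetilde{\mathrm{GL}}{}_2^+(\R)$. We may therefore assume that $Z$ takes values in $\Q[i]$, that $\Im Z(N(X))=\Z$, and that the objects of $M$ have phase one and central charge $-1$.

Choose $\lambda\in N(X)$ such that $(\lambda,-)$ is a positive multiple of $\Im Z$, and an object $T$ of class $\lambda$. If $\cE$ is the twisted universal family, then $\RcHom(T,\cE)$ has rank zero. So
\[
\cN_\lambda=\det\RcHom(T,\cE)^{-1}
\]
is an untwisted line bundle on $M$. Here and below, $\RcHom$ is taken relative to the base of the family.

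\begin{Thm}\label{thm:ample}
The line bundle $\cN_\lambda$ is ample.
\end{Thm}

Let $C$ be a smooth projective curve. For a family $\cG$ of objects of class $\ww$ over $C$, put
\[
\xi(\cG)=[R\mathrm{pr}_{X*}\cG]-\chi(\cO_C)\ww\in N(X).
\]
By Riemann--Roch, $\chi(G,\xi(\cG))=\deg\RcHom(G,\cG)$ for all $G\in\Ku(X)$. Thus $\xi$ is additive in triangles, and pulling back along a finite cover multiplies it by the degree. Twisting by a line bundle of degree $t$ adds $t\ww$.

Since the Brauer group of $C$ vanishes, a morphism $f\colon C\to M$ is given by a family $\cE$. The number $d=\Im Z(\xi(\cE))$ is a fixed positive multiple of $\deg f^*\cN_\lambda$. After passing to a finite cover and twisting, we may assume that
\begin{equation}\label{eq:norm}
Z(\xi(\cE))=id.
\end{equation}

For a coherent sheaf on $C$, let $\deg^+$ be the length of its torsion plus the sum of the positive degrees of its Harder--Narasimhan factors. Put $\deg^-=\deg^+-\deg$. For $K\in\Db(C)$ define
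\[
\delta(K)=\sum_j\bigl(\deg^+\cH^j(K)+\deg^-\cH^j(K)\bigr).
\]
This is the sum of the degrees of the cohomology objects of $K$ for the tilt of $\mathrm{Coh}\,C$ at slope zero. The degree is non-negative on that heart. Hence $\delta$ is subadditive in exact triangles.

\begin{Lem}\label{lem:delta}
Let $G\in\cP(0,1]$ be stable with $\Im Z(G)=1$. There is a constant $c$ such that, for every $f\colon C\to M$ and every corresponding family satisfying \eqref{eq:norm},
\[
\delta\bigl(\RcHom(\cE,G)\bigr)\leqslant cd .
\]
\end{Lem}

\begin{proof}
An object of $\cP(0,1]$ with $\Im Z=1$ is stable, or equivalently semistable, exactly when it has no non-zero subobject in $\cP(1)$. The objects $E$ of $M$ are simple in $\cP(0,1]$. Therefore every non-split extension of $E$ by $G$ is stable. So is the kernel of every non-zero map $G\to E$.

Put $K=\RcHom(\cE,G)$ and $z=Z(G)$. The fibers of $K$ have cohomology in degrees one and two only. So $\cH^1(K)$ is locally free, and $\cH^2(K)^\vee=\mathcal{H}om(G,\cE)$ by Serre duality. The ranks of these bundles are bounded independently of $f$.

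A line subbundle $\cL\subset\cH^1(K)$ of degree $t$ defines a family of non-split extensions
\[
G\boxtimes\cL^{-1}\to\cG\to\cE .
\]
Theorem~\ref{thm:families}.\eqref{fam:pos} gives $\Im\bigl((id-tz)(\bar z-1)\bigr)\leqslant0$, that is, $t\leqslant(1-\Re z)d$. A line subbundle $\cL\subset\cH^2(K)^\vee$ of degree $t$ defines a family of kernels
\[
\cG\to G\boxtimes\cL\to\cE .
\]
Here we get $\Im\bigl((tz-id)(\bar z+1)\bigr)\leqslant0$, that is, $t\leqslant(1+\Re z)d$.

The same inequalities hold on all finite covers of $C$. They say that the duals of $\cH^1(K)$ and $\cH^2(K)^\vee$ become nef after a twist of degree $(1+|\Re z|)d$. So all subbundles of $\cH^1(K)$ and $\cH^2(K)^\vee$ have slope at most $(1+|\Re z|)d$. Now
\[
\delta(K)=\deg K+2\deg^+\cH^1(K)+2\deg^+\bigl(\cH^2(K)^\vee\bigr),
\]
and it remains to bound $\deg K=-\chi(G,\xi(\cE))$.

Apply Theorem~\ref{thm:families}.\eqref{fam:pos} to the small deformations of $\sigma$ with $Z'(\vv)=-1$. They all satisfy $\Im Z'(\xi(\cE))\geqslant0$. Hence every real linear form $\nu$ on $N(X)$ with $\nu(\vv)=0$ satisfies $|\nu(\xi(\cE))|\leqslant c_\nu d$, with $c_\nu$ independent of $f$. These forms and $\Re Z$ span the dual of $N(X)\otimes\R$, and $\Re Z(\xi(\cE))=0$. This gives the required bound.
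\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:ample}]
The lattice $\ker\Im Z$ is hyperbolic and contains $\vv$. So it contains a class $\ww$ with $\ww^2>0$ and $(\ww,\vv)>0$. Add a large multiple of $\ww$ to any class with $\Im Z=1$. By Corollary~\ref{cor:nonempty}, we obtain a stable object $G\in\cP(0,1]$ with $\Im Z(G)=1$ and $([G],\vv)>0$.

Fix a closed point $m\in M$, corresponding to an object $E_m$. As $\chi(E_m,G)<0$, there is a non-split extension $G\to G'\to E_m$. Lemma~\ref{lem:delta} applies to $G$ and $G'$, and gives
\[
\delta\bigl(\RcHom(\cE,E_m)\bigr)\leqslant c_md .
\]
On $M$, the top cohomology sheaf $\mathcal{E}xt^2(\cE,E_m)$ has support $\{m\}$, and its formation commutes with base change. If $f$ is non-constant, its pullback is therefore a torsion sheaf of length at least $\len f^{-1}(m)$. Thus there is $\epsilon>0$ such that
\begin{equation}\label{eq:sesh}
\deg f^*\cN_\lambda\geqslant\epsilon\cdot\len f^{-1}(m)
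\end{equation}
for all non-constant $f$. The normalization \eqref{eq:norm} is harmless here, as both sides are multiplied by the degree of a cover.

We conclude by Seshadri's argument. Let $Y\subset M$ be an integral closed subspace of dimension $e>0$, and let $m\in Y$. On the blow-up of $Y$ at $m$, with exceptional divisor $D$, the class $\cN_\lambda-\epsilon D$ is nef by \eqref{eq:sesh}. Hence $\cN_\lambda^e\cdot Y\geqslant\epsilon^e>0$. The Nakai--Moishezon criterion for proper algebraic spaces \cite[Theorem~3.11]{Kol} shows that $\cN_\lambda$ is ample.
\end{proof}

\section{The Tate conjecture in characteristic two}\label{sec:tate}

\begin{Thm}\label{thm:tate2}
Let $k$ be the algebraic closure of a finitely generated field of characteristic two. The Tate classes in $H^4(X,\Q_\ell(2))$ are spanned by classes of algebraic cycles.
\end{Thm}

The primitive lattice of a complex cubic fourfold is the orthogonal complement of $E_6$ in the even unimodular lattice $\Lambda$ of signature $(26,2)$. Let $\Sh$ be the integral canonical model over $\Z_{(2)}$ of the Shimura variety of $\mathrm{GSpin}(\Lambda)$, with a small level subgroup $\mathsf K$ away from $2$. It carries the Kuga--Satake abelian scheme $A$. It also carries a lisse sheaf of quadratic spaces $V_\ell\subset\mathcal{E}nd(H^1(A,\Q_\ell))$ with fiber $\Lambda_\ell=\Lambda\otimes\Q_\ell$. We use the following properties of special endomorphisms, for which we refer to \cite[Appendix~A]{KM} and \cite[Section~4]{AGHM}.

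\begin{enumerate}[{\rm (S1)}]
\item The special endomorphisms of a geometric fiber $A_s$ form a positive definite lattice, which maps isometrically to $V_{\ell,s}$. At a complex point they are the Hodge classes in $\Lambda$. Over a connected base, an endomorphism which is special at one point is special everywhere.
\item The locus in the formal neighborhood of $s$ to which a given special endomorphism extends is defined by one equation.
\item There is a pro-\'etale $\mathsf K$-torsor $\Sh_\infty\to\Sh$ on which $V_\ell$ is trivialized. The action of $\mathsf K$ extends to the adelic group away from $2$, and it is compatible with quasi-isogenies of $A$ preserving special endomorphisms. Thus, if $\Sigma(\tilde s)\subset\Lambda_\ell$ is the span of the special endomorphisms at $\tilde s$, then $\Sigma(\tilde sg)=g^{-1}\Sigma(\tilde s)$ for $g\in\mathrm{GSpin}(\Lambda_\ell)$.
\end{enumerate}

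Let $\cP_\ell$ be the sheaf on $B_{\Z_{(2)}}$ with fibers $H^4_\prim(-,\Q_\ell(2))$. After adding an orientation and level structures at odd primes, we have a finite \'etale cover $B'\to B_{\Z_{(2)}}$ and a period map $B'\to\Sh$ with
\begin{equation}\label{eq:period}
V_\ell|_{B'}=\cP_\ell\oplus(E_6\otimes\Q_\ell).
\end{equation}
Over $\Q$, this is the period map used for cubic fourfolds in \cite{MP}. It extends over $\Z_{(2)}$ by the extension property of canonical models \cite{KM}, since $B'$ is smooth. The isomorphism \eqref{eq:period} extends by normality. By (S1) and specialization, $E_6$ consists of special endomorphisms at every point of $B'$.

\begin{Lem}\label{lem:special}
At a point of $B'(k)$, the Tate classes in $V_\ell$ are spanned by special endomorphisms.
\end{Lem}

\begin{proof}
Suppose first that the image $s\in\Sh$ of the point is defined over $\F_q$, and lift it to $\tilde s\in\Sh_\infty(\overline\F_q)$. Frobenius sends $\tilde s$ to $\tilde s\gamma$ for some $\gamma\in\mathsf K$. The action of $\gamma$ on $\Lambda_\ell$ is semisimple, as $V_\ell\subset\mathcal{E}nd(H^1(A,\Q_\ell))$. After enlarging $q$, its fixed space $T$ is the space of Tate classes. The subspaces $\Sigma=\Sigma(\tilde s)\subset T$ are non-degenerate and contain $E_6$. In particular $\dim T\geqslant6$, so $T$ is isotropic.

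Each $g\in\mathrm{Spin}(T)(\Q_\ell)$ commutes with $\gamma$. Hence $\tilde sg$ lies over the finite set $\Sh(\F_q)$. By (S3), the subspaces $g^{-1}\Sigma$ lie in finitely many orbits of the compact group $\mathsf K$. The orthogonal projector onto $\Sigma$ therefore has bounded orbit under $\mathrm{Spin}(T)(\Q_\ell)$. One-parameter unipotent subgroups act polynomially, so they fix this projector. They generate a Zariski dense subgroup, which acts irreducibly on $T$. Since $\Sigma\neq0$, we get $\Sigma=T$.

In general, spread the point out to a morphism $Y\to B'$ from a smooth connected variety over a finite field, so that the given Tate class $x$ is a global section. By the theorem of Zarhin and Mori \cite{Zar}, $x\in\End(A_Y)\otimes\Q_\ell$. By the first case, $x$ lies in the span of the special endomorphisms at a geometric closed point $s$. Both conditions define $\Q$-rational subspaces of $\End(A_s)\otimes\Q_\ell$. Their intersection is spanned by special endomorphisms of $A_Y$, by (S1).
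\end{proof}

\begin{Lem}\label{lem:monodromy}
No non-zero vector in a stalk of $\cP_\ell$ has finite orbit under $\pi_1(B_{\F_2})$.
\end{Lem}

\begin{proof}
The vectors with finite orbit form a lisse subsheaf. Its stalk at a cubic is stable under the automorphisms of that cubic, because $\mathrm{PGL}_6$ is connected. In characteristic two the Fermat cubic is a Hermitian hypersurface. By the lemma of Tate and Thompson \cite{HM}, its unitary group acts irreducibly on the primitive cohomology. So the subsheaf is zero or all of $\cP_\ell$. In the second case, every smooth cubic fourfold over $\overline\F_2$ would be supersingular. But the general one is ordinary \cite{Ill}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:tate2}]
Choose a point of $B'(k)$ over $X$, and let $\phi$ be a special endomorphism at this point. By Lemma~\ref{lem:special}, it suffices to show that its component $x$ in $\cP_\ell$ is algebraic. We may assume that $x\neq0$.

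By (S2), the locus in the formal neighborhood in $B'_W$ to which $\phi$ extends is defined by one element $f$ in the maximal ideal of $W[[t_1,\dots,t_{55}]]$. Suppose that $f$ is a unit times a power of $2$. Then $\phi$ extends over $k[[t_1,\dots,t_{55}]]$. Its generic fiber is defined over a finite extension of the function field of $B_{\F_2}$, which contradicts Lemma~\ref{lem:monodromy}.

Hence $f$ has a zero in characteristic zero, and $\phi$ extends over a lift of $X$. By (S1), $x$ is a rational Hodge class on $X_\C$. It is algebraic by Theorem~\ref{thm:complex}, and the cycle specializes to $X$.
\end{proof}

\section{Proofs of the main results}\label{sec:proofs}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The assertion on $\Stab^\dagger(\Ku(X))$ is Proposition~\ref{prop:extend}.

\step{1}{Tate classes are algebraic.}
Let $\vv\in N(X)$ be primitive, and choose a lift with $\vv\in N(X_\C)$. Then $\vv$ is primitive in $N(X_\C)$. By Theorem~\ref{thm:complex}, it is primitive in $\tH(\Ku(X_\C),\Z)$, and so it is not divisible by $\ell$ in $\tH_\ell(X)$. Thus $N(X)\otimes\Z_\ell$ is a saturated submodule.

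Let $k$ be the algebraic closure of a finitely generated field. The primitive Tate classes of $X$ are spanned over $\Q_\ell$ by algebraic cycles. This is proved in \cite{MP} for odd $p$, and in Theorem~\ref{thm:tate2} for $p=2$. So $N(X)\otimes\Z_\ell$ has finite index in the module of Tate classes. Being saturated, it is the whole module.

\step{2}{Non-emptiness.}
A stable object $E$ of class $\vv$ satisfies $\dim\Ext^1(E,E)=\vv^2+2$, so $\vv^2\geqslant-2$. The converse is Corollary~\ref{cor:nonempty}. If $\vv^2=-2$, Serre duality gives a non-zero map between any two objects of $M=M_\sigma(\vv)$. Then $M$ is a reduced point, and there is nothing more to prove. From now on $n\geqslant1$.

\step{3}{A projective lift.}
Normalize $\sigma$ and choose $\lambda$ as in Section~\ref{sec:proj}. By Theorem~\ref{thm:lift}, there is a lift with $\vv,\lambda\in N(X_\C)$. Extend $\sigma$ to $\us$ by Proposition~\ref{prop:extend}.

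There is no strictly semistable object of class $\vv$ on $X_\C$. Otherwise its Jordan--H\"older factors would specialize, and their direct sum would be strictly semistable on $X$. By Theorem~\ref{thm:families}.\eqref{fam:proper}, we obtain a proper algebraic space $\cM$ over $R$ with special fiber $M$. Its geometric generic fiber is of $\mathrm{K3}^{[n]}$ type by Theorem~\ref{thm:complex}.

After extending $R$, the class $\lambda$ is represented by an object of $\Ku(\cX)$. So $\cN_\lambda$ extends to $\cM$. By Theorem~\ref{thm:ample} and openness of ampleness, $\cM$ is projective over $R$.

\step{4}{Smoothness and connectedness.}
At a closed point, the complete local ring of $\cM$ is a quotient of $R[[u_1,\dots,u_{2n}]]$, since the tangent space of $M$ has dimension $2n$. If the point lies in the closure $\cM^\circ$ of the generic fiber, the local ring has dimension at least $2n+1$. Its completion is then the full power series ring. Thus $\cM^\circ$ is a connected component of $\cM$, and it is smooth over $R$. Its special fiber $M^\circ$ is connected.

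To prove that $M=M^\circ$, we use Mukai's argument in the form given in \cite[Section~4]{KLS}. For $[E]\in M$, consider the twisted complex $K_E=\RcHom(E,\cE)[1]$ on $M^\circ$. We define rational Chern classes of twisted complexes by means of a fixed twisted vector bundle. By Grothendieck--Riemann--Roch, $\deg c_{2n}(K_E)$ depends only on $\vv$. If $[E]\notin M^\circ$, then $K_E$ is a vector bundle of rank $2n-2$, and this degree is zero.

If $[E]\in M^\circ$, then $K_E$ is a vector bundle away from $[E]$. Near $[E]$ it has the form $\cO\to\cO^{2n}\to\cO$. The linear parts of the two maps are the Yoneda products, so the entries of each map generate the maximal ideal. Blow up $[E]$, and let $D$ be the exceptional divisor. Dividing both maps by the equation of $D$ gives a monad. Its cohomology is a twisted bundle $\cG$ of rank $2n-2$, and
\[
c(K_E)=c(\cG)(1-D^2),\qquad c(\cG|_D)=(1-t^2)^{-1},\qquad t=-D|_D .
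\]
Hence $\deg c_{2n}(K_E)=\int_Dt^{2n-1}=1$. It follows that $M=M^\circ$ and $\cM=\cM^\circ$.

\step{5}{The symplectic form and cohomology.}
By Serre duality on the fibers, the Yoneda product is a perfect pairing on $T_{\cM/R}$ with values in the line bundle $\mathcal{E}xt^2(\cE,\cE)$. This line bundle is trivial on the generic fiber. It is therefore trivial, as $M$ is an irreducible principal divisor. On the generic fiber the pairing is Mukai's symplectic form, which is alternating and closed. By flatness the same holds on $\cM$, and hence on $M$.

The specialization map of fundamental groups is surjective, so $M$ is simply connected. This proves \eqref{main1}. The twisted universal family exists on $\cM\times_R\cX$. Hence \eqref{main2} follows from Theorem~\ref{thm:complex} by smooth and proper base change.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:tate}]
Let $x\in H^4(X,\Z_\ell(2))$ be a Tate class. By the description of the Mukai lattice, there is $y\in\tH_\ell(X)$ with $c_2(y)\equiv x$ modulo $\Z_\ell H^2$: take a topological $K$-theory class with $\Z_\ell$-coefficients and second Chern class $x$, and project it to $\Ku$. The class $y$ is Tate. By Theorem~\ref{thm:main}, $y=\sum a_i\ch(E_i)$ with $a_i\in\Z_\ell$ and $E_i\in\Ku(X)$. Since $c_2$ is additive modulo $H^2$, we get $x\equiv\sum a_ic_2(E_i)$ modulo $\Z_\ell H^2$.
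\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:k3}]
The conditions are necessary. The class of a point of $S$ is isotropic, and for $\alpha=0$ it spans a hyperbolic plane together with the class of $\cO_S$.

Conversely, let $\vv$ be primitive and isotropic, and let $\sigma$ be $\vv$-generic. Then $S=M_\sigma(\vv)$ is a smooth projective surface with trivial canonical bundle. It lifts to a K3 surface, so $\chi(\cO_S)=2$ and $S$ is a K3 surface. The twisted universal family defines a functor $\Db(S,\alpha)\to\Ku(X)$. It is bijective on all $\Ext$-groups between skyscraper sheaves, by stability, the identification $T_S=\mathcal{E}xt^1(\cE,\cE)$, and Serre duality. So it is fully faithful \cite{Bri99}.

Since the Serre functor is $[2]$, the category $\Ku(X)$ is the orthogonal direct sum of the image and its complement. Correspondingly $N(X)=N_1\oplus N_2$, and every stable object has class in $N_1$ or $N_2$. If the complement were non-zero, it would contain a stable object, so $N_2\neq0$. But every primitive class of positive square is the class of a stable object for some stability condition, by Theorem~\ref{thm:main}. Such classes do not all lie in $N_1\cup N_2$. Thus the functor is an equivalence.

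If $(\vv,\vv')=1$ for some $\vv'\in N(X)$, the determinant construction for $\vv'$ gives a line bundle twisted by $\alpha^{\pm1}$, so $\alpha=0$. Finally, for a supersingular cubic over $\overline\F_p$, the lattice $N(X)$ is indefinite of rank $24$ by Theorem~\ref{thm:main}. It is isotropic by Meyer's theorem.
\end{proof}

\end{document}
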